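\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[linktocpage=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\SL}{\mathrm{SL}_n(\R)}
\newcommand{\SLt}{\mathrm{SL}_3(\R)}
\newcommand{\sph}{\mathbf{S}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title{The decay of Fourier multipliers in $\SL$}
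\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how fast a smooth symbol must decay at infinity to define a Fourier $L_p$-multiplier in higher rank. In $\SLt$ we solve the problem for every $p$, up to logarithmic factors. Our Mikhlin condition matches the rigidity estimate of Lafforgue and de la Salle for $p>4$, and logarithmic decay suffices for $\frac43 \le p \le 4$. The key is an $L_4$-inequality proved directly in the group algebra, with no transference from Schur multipliers.

In $\SL$ we show that radial multipliers decay at a rate which is quadratic in the rank, where a linear rate was known, and we prove a converse. In particular, given $s>0$, the symbol $|g|^{-s}$ is a completely bounded $L_p$-multiplier for all $1<p<\infty$ if and only if $s \ge \frac n2 [\frac{n-1}{2}]$. In every semisimple Lie group, the square root of the Harish-Chandra function is enough decay for all $1<p<\infty$, and this power cannot be lowered in general.
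\end{abstract}

\maketitle

\addtolength{\parskip}{+1ex}

\section*{\bf Introduction}

This paper is about the behavior at infinity of multipliers on semisimple Lie groups. Let $\G$ be a unimodular group with left regular representation $\lambda$ and group von Neumann algebra $\mathcal{L}(\G)$. A bounded continuous symbol $m \colon \G \to \C$ defines the Fourier multiplier $T_m \colon \lambda(f) \mapsto \lambda(mf)$, and we write
$$\|m\|_{M_p} = \big\| T_m \colon L_p(\mathcal{L}(\G)) \to L_p(\mathcal{L}(\G)) \big\|_{\mathrm{cb}}.$$
We call $m$ an $L_p$-multiplier when this is finite. In $\R^n$, the H\"ormander-Mikhlin criterion asks for no decay of the symbol itself. In higher rank, decay is compulsory. Lafforgue and de la Salle \cite{LdlS} proved that $\mathrm{SO}(3)$-biinvariant symbols in $\mathcal{C}_0(\SLt)$ obey
\begin{equation} \tag{AR} \label{AR}
\big| m \big( \diag(e^t,1,e^{-t}) \big) \big| \lesssim e^{-\delta |t|} \|m\|_{M_p} \quad \mbox{for} \quad p>4, \quad \delta < \frac12 - \frac2p.
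\end{equation}

Parcet, Ricard and de la Salle \cite{PRS} found the first Mikhlin condition in $\SL$. It has the expected Euclidean form near the identity. At infinity it forces the symbol, up to an additive constant, to decay like $\max\{\|g\|,\|g^{-1}\|\}^{-[n^2/2]-1}$, and so to be integrable. The theorem was extended to simple Lie groups in \cite{CGPT}, and Caspers \cite{Ca} obtained biinvariant multipliers with milder decay for $p$ close to $2$. In the opposite direction, \cite{PRS} shows that radial multipliers decay at a rate which is linear in $n$. The two exponents differ by a factor of order $n$, and it was not known which of them is closer to the truth, or whether \eqref{AR} is optimal.

Very recently, Lai and Liu \cite{LL} bounded certain smooth cutoffs on $\mathrm{SL}_3$ as Schur multipliers on $S_4$, and obtained approximate identities exactly for $\frac43 \le p \le 4$. Schur bounds do not imply Fourier bounds on general nonamenable groups \cite{GPPW}, and the local transference of \cite{PRS} loses a power of $\|g\|$. Sharp sufficient conditions therefore need arguments which work in the group algebra itself.

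\noindent \textbf{I. Main results.} We write $d_L^\alpha$ and $d_R^\beta$ for iterated Lie derivatives on the left and on the right. They are compositions of $\frac{d}{dt}\big|_{t=0} m(e^{t\mathrm{X}} g)$, respectively $\frac{d}{dt}\big|_{t=0} m(g e^{t\mathrm{X}})$, with $\mathrm{X}$ in a fixed basis of the Lie algebra. As in \cite{PRS}, matrices carry the norm $|g|^2 = \frac1n \tr(g^*g)$. Given $g \in \SLt$ with singular values $s_1 \ge s_2 \ge s_3$, set
$$\w(g) = \max \Big\{ \frac{s_1}{s_2}, \frac{s_2}{s_3} \Big\} \qquad \mbox{and} \qquad \delta_p = \max \Big\{ 0, \, 2 \Big| \frac12 - \frac1p \Big| - \frac12 \Big\}.$$
Thus $\delta_p = 0$ for $\frac43 \le p \le 4$, and $\delta_p = \frac12 - \frac2p$ for $p \ge 4$.

\begin{TheoA}
There is an integer $N$ with the following property. Let $1 \le p \le \infty$ and assume that $m \in \mathcal{C}^N(\SLt)$ satisfies
$$\big| d_L^\alpha d_R^\beta m(g) \big| \le \w(g)^{-\delta_p} \big( 1 + \log \w(g) \big)^{-23} \quad \mbox{for all} \quad |\alpha| + |\beta| \le N.$$
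Then $\|m\|_{M_p}$ is bounded by an absolute constant.
\end{TheoA}

\noindent a) \textit{The range $p>4$.} Here the Mikhlin condition meets rigidity. The function $|g|^2/|g^{-1}| + |g^{-1}|^2/|g|$ is biinvariant, comparable to $\w$, and dominates its own Lie derivatives. Its power of order $-\delta$ is an $L_p$-multiplier for $\delta > \delta_p$ by Theorem A, and it is not for $0 < \delta < \delta_p$ by \eqref{AR}. So the exponents in Theorem A and in \eqref{AR} are both optimal. The range $p < \frac43$ is dual to this one.

\noindent b) \textit{The range $\frac43 \le p \le 4$.} Here polynomial decay in the word length is enough, against exponential volume growth. Some decay is needed for every $p \neq 2$. Indeed, $g_{11}/|g|$ has bounded Lie derivatives. If we evaluate it at $D k D$ with $k \in \mathrm{SO}(3)$ and $D = \diag(t^2,t^{-1},t^{-1})$, it tends to $\sqrt3 \operatorname{sgn}(k_{11})$ as $t \to \infty$. This is the spherical Hilbert transform, which is unbounded on $S_p$ by \cite{PST}.

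Our second result concerns radial symbols in all ranks. For $n \ge 3$ and $p > 2$ define
$$\sigma_n = \frac n2 \Big[ \frac{n-1}{2} \Big] \qquad \mbox{and} \qquad c_n(p) = \max_{1 \le k < \frac n2} \ kn \Big( \frac12 - \frac{n-k}{p(n-2k)} \Big).$$
Note that $c_n(p) \to c_n(\infty) = \sigma_n$ as $p \to \infty$. Let $S_m$ be the Schur multiplier with symbol $m(x^{-1}y)$. Its norm on the Schatten class $S_p(L_2(\G))$ is at most $\|m\|_{M_p}$, see \cite{CS}.

\begin{TheoB}
Let $\G = \SL$ with $n \ge 3$.
\begin{itemize}
\item[i)] Let $2 + \frac{2}{n-2} < p \le \infty$ and $m(g) = \varphi(|g|)$, with $\varphi$ continuous. If $S_m$ is bounded on $S_p(L_2(\G))$, then $\varphi$ has a limit $\varphi_\infty$ at infinity and
$$|\varphi(x) - \varphi_\infty| \le C_{n,p} \, \|S_m\|_{\mathcal{B}(S_p)} \, x^{-c_n(p)}.$$
\item[ii)] Let $1 \le p \le \infty$ and $s > \sigma_n |1 - \frac2p|$. Let $m$ be a smooth function on $M_n(\R)$ whose Euclidean derivatives satisfy $|\partial^\gamma m(X)| \le (1+|X|)^{-s-|\gamma|}$ up to some order depending only on $n$. Then its restriction to $\G$ is an $L_p$-multiplier.
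\end{itemize}
In particular, for $s>0$, the symbol $|g|^{-s}$ is an $L_p$-multiplier for every $1<p<\infty$ if and only if $s \ge \sigma_n$.
\end{TheoB}

For each fixed $p > 2$, taking $(n-2k)/n$ close to $1/\sqrt{p-1}$ gives
$$c_n(p) \sim \frac{n^2}{4} \Big( 1 - \frac{2\sqrt{p-1}}{p} \Big) \quad \mbox{as} \quad n \to \infty.$$
The critical decay of radial multipliers is thus of order $n^2$ for every $p \neq 2$. It was the sufficient condition in \cite{PRS} which had the right order of magnitude.

The last result holds in any connected noncompact semisimple Lie group $\G$ with finite center. Let $\Xi$ be its Harish-Chandra function.

\begin{TheoC}
Let $1 \le p \le \infty$ and $\theta > |\frac12 - \frac1p|$. Assume that
$$|d_L^\gamma m(g)| + |d_R^\gamma m(g)| \le \Xi(g)^\theta \quad \mbox{for all} \quad |\gamma| \le \Big[ \frac{\dim \G}{2} \Big] + 1.$$
Then $m$ is an $L_p$-multiplier. In particular, $\theta = \frac12$ suffices for all $1<p<\infty$. No smaller value does when $\G = \SL$ and $n \ge 3$ is odd.
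\end{TheoC}

Integrability corresponds to $\theta > 2$. The price of this gain is that we differentiate on both sides, while \cite{CGPT,PRS} differentiate on one side only.

\noindent \textbf{II. Structure of the proof.} There are three independent arguments.

\noindent a) \textit{An invariant $L_4$-inequality.} The fourth power of the $L_4$-norm is an integral over quadrilaterals modulo $\G$. The Schur multiplier arguments of \cite{LL} localize around a base point, which is not available here. We use instead the kernel $|\det(v_1,v_2,v_3)|^{-s}$. It is invariant, and it is positive definite in any two of its variables, being the Knapp-Stein kernel of $\mathrm{SL}_2(\R)$. Its symmetry makes a row estimate and a column estimate control each other, a self-improvement in the spirit of Cotlar's identity, see \cite{MR}. Oscillating symbols are reduced to this kernel by means of the line through two points of the projective plane. This replaces the planar orthogonality behind the $L_4$-theory of Bochner-Riesz means \cite{CaSj,Co}.

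\noindent b) \textit{Factorization through an intermediate point.} Our $L_\infty$-bounds come from writing $m(x^{-1}y)$ as an average of kernels of bounded norm. The cost is the geometric mean of two volumes. Parabolic coordinates make both volumes small.

\noindent c) \textit{Grassmannians.} The method of \cite{Laf,dLdlS,LdlS,PRS} restricts the symbol to a sphere and tests it near the orthogonality of two lines. We test it near the orthogonality of two $k$-planes, which has codimension $k^2$. The corresponding Radon transform degenerates at singular frequencies, but radial symmetry lets us avoid them.

\section{\bf Factorization of kernels}

Given a kernel $M$, let $\|M\|_S$ be the infimum of $\sup_x \|A(x)\| \sup_y \|B(y)\|$ over all Hilbert space factorizations $M(x,y) = \langle A(x), B(y) \rangle$. This norm is submultiplicative for the pointwise product. We call $x$ the row and $y$ the column. We shall use the following standard facts. First, $\|m\|_{M_\infty} = \|m(x^{-1}y)\|_S$, see \cite{BF}. Next, $\|m\|_{M_2} = \sup |m|$ and $\|m\|_{M_p} = \|m\|_{M_{p'}}$. Finally, $\|m\|_{M_p}$ is log-convex in $1/p$, and it is invariant under left and right translations of $m$.

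By a \emph{bump} on $\R^d$ we mean a function supported in a ball of radius $O(1)$, with $\mathcal{C}^N$-norm $O(1)$. Every statement on bumps holds for $N$ large enough in terms of the dimension. We call $\zeta(x,y)$ \emph{additive} if it is the sum of a function of $x$ and a function of $y$.

\begin{lemma} \label{glue}
The following estimates hold.
\begin{itemize}
\item[i)] If $F$ is a bump and $\zeta$ is additive with values in $\R^d$, then $\|F \circ \zeta\|_S \lesssim 1$.
\item[ii)] Let $M = \int M_z \, dz$, where $M_z(x,y) = \langle A_z(x), B_z(y) \rangle$ for vectors of norm $O(1)$ which are measurable in $z$. If $M_z(x,y) = 0$ unless $z \in Z_x \cap Z^y$, then
$$\|M\|_S \lesssim \sup_x |Z_x|^{\frac12} \sup_y |Z^y|^{\frac12}.$$
\end{itemize}
\end{lemma}

\dem For i), Fourier inversion writes $F \circ \zeta$ as an absolutely convergent integral of products of unimodular functions of $x$ and $y$. For ii), use the vectors $(1_{Z_x}(z) A_z(x))_z$ and $(1_{Z^y}(z) B_z(y))_z$ in the direct integral. \fin

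In particular, the norm of a block diagonal kernel is controlled by the supremum of the norms of its blocks.

\section{\bf An invariant $L_4$-inequality} \label{S2}

In this section $\G = \SLt$ and $0 < s \le \frac18$. Constants do not depend on $s$. The letters $e, e', u, \omega, \omega', \omega_j$ denote independent random vectors with the uniform law $\sigma$ on $\sph$, and $\E$ is the expectation.

\subsection{Quartic forms}

Fix $f \in \mathcal{C}_c(\G; M_d(\C))$. Given a continuous function $W$ on $\G^4$, invariant under simultaneous left translations, set
$$\langle W \rangle = \int W(x,x',y,y') \, \tr \big[ f(x^{-1}y) f(x'^{-1}y)^* f(x'^{-1}y') f(x^{-1}y')^* \big].$$
Here one variable is frozen and the other three are integrated over $\G$. By unimodularity, it does not matter which one is frozen. Writing $\|f\|_4$ for the norm of $\lambda(f)$ in $L_4(M_d \otimes \mathcal{L}(\G))$, Plancherel's theorem gives $\langle 1 \rangle = \|f * f^*\|_2^2 = \|f\|_4^4$.

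We write $W \preceq_x W'$ if $W' - W$ is a positive definite kernel in $(x,x')$ for each fixed $(y,y')$, and we define $\preceq_y$ symmetrically. Either relation implies
\begin{equation} \label{mono}
\langle W' - W \rangle \ge 0.
\end{equation}
Indeed, the trace above equals $\tr(B_y B_{y'}^*)$ with $B_y = f(x^{-1}y) f(x'^{-1}y)^*$. It also equals $\tr(C_x C_{x'}^*)$ with $C_x = f(x^{-1}y')^* f(x^{-1}y)$.

\subsection{The determinant kernel}

For $v \in \R^3 \setminus \{0\}$ let
$$K_v(v_1,v_2) = |\det(v,v_1,v_2)|^{-s}.$$
Since $4s \le \frac12$, homogeneity and invariance of the determinant give
\begin{equation} \label{mom}
\big( \E \, K_v(y\omega_1, y\omega_2)^4 \big)^{\frac14} \lesssim |y^{-1}v|^{-s} \quad \mbox{for} \quad y \in \G.
\end{equation}
Call a complex measure $\mu$ on $\R^3$ \emph{admissible} if it is a finite sum of push-forwards $y_*(\phi \sigma)$, with $y \in \G$ and $\phi$ bounded. For kernels on $\R^3$, we write $K \preceq K'$ if $\iint (K'-K) \, d\mu \, d\overline{\mu} \ge 0$ for all admissible $\mu$. All our kernels belong to $L_4(|\mu| \otimes |\mu|)$, so they and their pairwise products are Hilbert-Schmidt operators on $L_2(|\mu|)$. Hence these inequalities extend to square integrable densities, and Schur's product theorem applies: $0 \preceq K_j \preceq K_j'$ for $j=1,2$ implies $K_1K_2 \preceq K_1'K_2'$. The averages defined below are continuous in the group variables, by uniform integrability.

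\begin{lemma} \label{pencil}
We have $K_v \succeq 0$. Moreover, let $|e|=1$ and let $(\rho,\theta)$ be polar coordinates of the orthogonal projection of a vector on $e^\perp$. Let $\Gamma$ be $\pi$-periodic, with $|\Gamma| \le 1$ and $|\Gamma'(\theta)| \le B/|\sin(\theta - \theta_0)|$ for some $B \ge 1$. Then $F = \rho^{-s} \Gamma(\theta)$ satisfies
$$F \otimes \overline{F} \preceq C B^2 s^{-2} K_e.$$
\end{lemma}

\dem We have $K_e(v_1,v_2) = \rho_1^{-s} \rho_2^{-s} |\sin(\theta_1 - \theta_2)|^{-s}$ and the classical expansion
$$|\sin \theta|^{-s} = \sum_{j \in \Z} c_j e^{2ij\theta}, \qquad c_j = c_0 \prod_{l=0}^{|j|-1} \frac{l + s/2}{l+1-s/2} \gtrsim s (1+|j|)^{s-1}.$$
If $\mu$ is admissible, the image of $\rho^{-s} \mu$ under $\theta$ has a bounded density. Setting $\mu_j = \int e^{2ij\theta} \rho^{-s} d\mu$, we get
$$\iint K_e \, d\mu \, d\overline{\mu} = \sum_j c_j |\mu_j|^2 \qquad \mbox{and} \qquad \int F d\mu = \sum_j \widehat{\Gamma}(j) \mu_j.$$
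The first assertion follows by homogeneity in $v$. Next, the hypothesis on $\Gamma$ gives $\|\Gamma(\cdot + h) - \Gamma\|_2^2 \lesssim B^2 |h|$, so that $\sum_{|j| \approx 2^l} |\widehat{\Gamma}(j)|^2 \lesssim B^2 2^{-l}$. Therefore
$$\sum_j |\widehat{\Gamma}(j)|^2 / c_j \lesssim B^2 s^{-1} \sum_{l \ge 0} 2^{-ls} \lesssim B^2 s^{-2},$$
and we conclude by the Cauchy-Schwarz inequality. \fin

The following function plays the role of a square function:
$$U(x,x',y,y') = \E \big[ \, |\det(xe, y\omega, y'\omega')|^{-s} \, |\det(x'e', y\omega, y'\omega')|^{-s} \big].$$

\begin{lemma} \label{boot}
We have $0 \le \langle U \rangle \lesssim \|f\|_4^4$.
\end{lemma}

\dem Set $k(x,x',y) = \E |\det(xe,x'e',y\omega)|^{-s}$. We claim that
\begin{equation} \label{dom}
0 \preceq_x U \preceq_x C \big( k(x,x',y) + k(x,x',y') \big).
\end{equation}
Fix $y,y'$ and finitely many scalars $a_x$. Put $\mu = \sum_x a_x \, x_*\sigma$ and
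$$P(v,v') = \int |\det(\xi,v,v')|^{-s} d\mu(\xi), \qquad Q(v) = \iint K_v \, d\mu \, d\overline{\mu}.$$
Then $\sum a_x \overline{a_{x'}} \, U = \E |P(y\omega,y'\omega')|^2$ and $\sum a_x \overline{a_{x'}} \, k(x,x',y) = \E \, Q(y\omega)$. Given a positive admissible measure $\nu$, apply the Cauchy-Schwarz inequality for the positive form $K_v$ to the measures $\mu$ and $P(v,\cdot)\nu$. This yields
\begin{equation} \label{cs}
\int |P(v,v')|^2 d\nu(v') \le \|K_v\|_{L_2(\nu \otimes \nu)} \, Q(v).
\end{equation}
Let $g = y'^{-1}y$ and $\Sigma = \{\omega \in \sph : |g\omega| < 1\}$. When $\omega \notin \Sigma$, we use \eqref{cs} with $v = y\omega$ and $\nu = y'_*\sigma$. By \eqref{mom} the constant is $O(|g\omega|^{-s}) = O(1)$. Hence these $\omega$ contribute $O(\E \, Q(y\omega))$ to $\E|P|^2$.

On $\Sigma$ we exchange the two arguments of $P$, which is symmetric. Namely, we use \eqref{cs} with $v = y'\omega'$ and $\nu = y_*(1_\Sigma \sigma)$. There is a unit vector $\omega_0$ with $|g\omega| \ge \|g\| \, |\langle \omega,\omega_0 \rangle|$, so $\sigma(\Sigma) \le \|g\|^{-1}$. By H\"older's inequality and \eqref{mom},
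$$\|K_v\|_{L_2(\nu \otimes \nu)} \lesssim \sigma(\Sigma)^{\frac12} |g^{-1}\omega'|^{-s} \le \|g\|^{s - \frac12} \le 1.$$
Thus $\Sigma$ contributes $O(\E \, Q(y'\omega'))$, and \eqref{dom} is proved.

Now freeze $x$ at the identity. Then $\langle k(x,x',y) \rangle$ is the $L_2$-inner product of $f * f^*$ with
$$x' \mapsto \int_\G k(1,x',y) f(y) f(x'^{-1}y)^* \, dy,$$
and $\langle k(x,x',y') \rangle$ is its conjugate. The squared $L_2$-norm of the last function is $\langle k(x,x',y) k(x,x',y') \rangle$. Put $U'(x,x',y,y') = U(y,y',x,x')$. Jensen's inequality in $(e,e')$ gives $k(x,x',y) k(x,x',y') \preceq_y U'$. By \eqref{mono} and \eqref{dom}, we obtain the first of the inequalities
$$\langle U \rangle \lesssim \langle U' \rangle^{\frac12} \|f\|_4^2 \qquad \mbox{and} \qquad \langle U' \rangle \lesssim \langle U \rangle^{\frac12} \|f\|_4^2.$$
The second one is the first applied to $f^*$. Both $\langle U \rangle$ and $\langle U' \rangle$ are finite, since $f$ has compact support. The assertion follows. \fin

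\subsection{Coefficients of the degenerate principal series}

Given $\varepsilon \in \{0,1\}$, we write $[t]^z = [t]_\varepsilon^z = |t|^z \operatorname{sgn}(t)^\varepsilon$.

\begin{proposition} \label{coef}
Let $z = s + i\tau$, $h \in \mathcal{C}^1(\sph)$ and $h' \in L_\infty(\sph)$. Then the symbol $m(g) = \E \big[ h(u) h'(\omega) [\langle u, g\omega \rangle]^{-z} \big]$ satisfies
$$\|m\|_{M_4} \lesssim \frac{1+|\tau|}{s} \, \|h\|_{\mathcal{C}^1} \|h'\|_\infty.$$
\end{proposition}

\dem Assume that both norms equal $1$. Let $M(v) = \E [h(u) [\langle u,v \rangle]^{-z}]$, and let $M_e(v)$ be the same average taken over the circle $\sph \cap e^\perp$. Then $M = \E M_e$. Define
$$\beta(x,x',y) = \E \big[ M(x^{-1}y\omega) \overline{M(x'^{-1}y\omega)} \big].$$
By the Cauchy-Schwarz inequality in $\omega$, we have $m(x^{-1}y) \overline{m(x'^{-1}y)} \preceq_x \beta(x,x',y)$. Multiplying by the conjugate inequality at $y'$ and using \eqref{mono},
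\begin{equation} \label{step1}
\|mf\|_4^4 \le \big\langle \beta(x,x',y) \overline{\beta(x,x',y')} \big\rangle.
\end{equation}

Fix $x,x',e,e'$. Since we work in $\R^3$, there is a nonzero linear form $\ell$ which vanishes at both $xe$ and $x'e'$. Off its kernel, we factorize
$$M_e(x^{-1}v) \overline{M_{e'}(x'^{-1}v)} = F(v) \overline{F'(v)},$$
where $F(v) = M_e(x^{-1}v) [\ell(v)]^{i\tau}$ and $F'(v) = M_{e'}(x'^{-1}v) [\ell(v)]^{i\tau}$. Let $(\rho,\theta)$ be the coordinates of $x^{-1}v$ from Lemma \ref{pencil}. Then $M_e(x^{-1}v) = \rho^{-z} A(\theta)$, where $A$ is the convolution of $h$ with $[\cos]^{-z}$ on the circle. In particular $\|A\|_{\mathcal{C}^1} \lesssim 1$ and $A(\theta + \pi) = (-1)^\varepsilon A(\theta)$. Since $\ell(xe) = 0$, we also have $\ell(v) = c \rho \sin(\theta - \theta_0)$. The oscillation in $\rho$ cancels:
$$F(v) = [c]^{i\tau} \rho^{-s} A(\theta) [\sin(\theta - \theta_0)]^{i\tau}.$$
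Lemma \ref{pencil} gives $F \otimes \overline{F} \preceq L K_{xe}$ with $L = C(1+|\tau|)^2 s^{-2}$. In the same way $F' \otimes \overline{F'} \preceq L K_{x'e'}$. Therefore, for $\mu = \sum_y a_y \, y_*\sigma$, Jensen's inequality and Schur's product theorem yield
$$\Big| \sum_y a_y \beta(x,x',y) \Big|^2 \le \E \Big| \int F \overline{F'} d\mu \Big|^2 \le L^2 \, \E \iint K_{xe} K_{x'e'} \, d\mu \, d\overline{\mu}.$$
This says that $\beta(x,x',y) \overline{\beta(x,x',y')} \preceq_y L^2 U$. By \eqref{step1} and Lemma \ref{boot} we get $\|mf\|_4^4 \lesssim L^2 \|f\|_4^4$, uniformly in the matrix size $d$. \fin

\section{\bf Proof of Theorem A}

We keep $\G = \SLt$. Given $\Lambda_1, \Lambda_2 \ge 1$ and a bump $\Psi$ on $M_3(\R) \times M_3(\R)$, put
$$m_\Psi(g) = \Psi \Big( \frac{g}{\Lambda_1}, \frac{g^{-1}}{\Lambda_2} \Big), \qquad \mathrm{W} = \frac{\Lambda_1^2}{\Lambda_2} + \frac{\Lambda_2^2}{\Lambda_1}, \qquad R = 1 + \log(\Lambda_1\Lambda_2).$$

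\subsection{The $L_\infty$-estimate}

\begin{proposition} \label{inf3}
We have $\|m_\Psi\|_{M_\infty} \lesssim R^3 \, \mathrm{W}^{\frac12}$.
\end{proposition}

\dem By the Iwasawa decomposition, write $x = n_1 2^{j} q_1$ and $y = n_2 2^{j'} q_2$. Here $n_1,n_2$ are upper unipotent, $2^j$ and $2^{j'}$ are diagonal with entries in $2^\Z$, and $q_1,q_2$ lie in a fixed compact subset of $\G$. Put $a = 2^{j'-j} = \diag(a_1,a_2,a_3)$. The kernel $m_\Psi(x^{-1}y)$ vanishes unless $\Lambda_2^{-1} \lesssim a_i \lesssim \Lambda_1$, which leaves $O(R^2)$ values of $a$. For each of them the kernel is block diagonal in $j$. Conjugating $n_1$ and $n_2$ by $2^j$, it suffices to treat the block $j=0$, where $x^{-1}y = q_1^{-1} h q_2$ and $h = n_1^{-1} n_2 a$.

Let $\xi_i, \eta_i, \zeta_i$ be the entries $(1,2), (2,3), (1,3)$ of $n_i$, and set
$$\xi = \xi_2 - \xi_1, \quad \eta = \eta_2 - \eta_1, \quad \zeta = \zeta_2 - \zeta_1 - \xi_1\eta, \quad \zeta' = \zeta_2 - \zeta_1 - \xi_2\eta = \zeta - \xi\eta.$$
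The off-diagonal entries of $h$ are $a_2\xi, a_3\eta, a_3\zeta$. Those of $h^{-1}$ are $-\xi/a_1$, $-\eta/a_2$, $-\zeta'/a_1$. Our block is thus a bump in the variables $(q_1,q_2,\xi/A,\eta/B,\zeta/Z,\zeta'/Z')$, where
$$A = \min \Big\{ \frac{\Lambda_1}{a_2}, \Lambda_2a_1 \Big\}, \quad B = \min \Big\{ \frac{\Lambda_1}{a_3}, \Lambda_2a_2 \Big\}, \quad Z = \frac{\Lambda_1}{a_3}, \quad Z' = \Lambda_2a_1.$$
Both $Z'/Z = \Lambda_2/(\Lambda_1a_2)$ and its inverse are $O(\mathrm{W})$. We assume $Z \le Z'$. In the other case one exchanges $\zeta$ with $\zeta'$ and rows with columns.

On the support we have $|\xi\eta| \lesssim Z'$. Use a smooth partition of unity into the region $|\xi| \lesssim \min\{A, Z'/B\}$ and $O(R)$ dyadic regions for larger $|\xi|$. On each region there are $A' \lesssim A$ and $B' \le B$ such that $|\xi| \lesssim A'$, $|\eta| \lesssim B'$ and $A'B' \le Z'$. Substituting $\zeta' = \zeta - \xi\eta$, each piece becomes a bump in $(q_1,q_2,\xi/A',\eta/B',\zeta/Z)$. The only nonadditive term in these variables is $\xi_1\eta/Z$. By Fourier inversion, it is enough to prove for a fixed smooth cutoff $\chi$ and all $\tau \in \R$ that
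$$\big\| \chi(\xi/A') \chi(\eta/B') e^{i\tau \xi_1\eta/Z} \big\|_S \lesssim T^{\frac12}, \quad \mbox{where} \quad T = 1 + |\tau| A'B'/Z \lesssim (1+|\tau|) \mathrm{W}.$$

Split the rows according to the interval of length $A'/T$ which contains $\xi_1$. If this interval has center $c$, the factor $e^{i\tau c\eta/Z}$ has norm $1$. The remaining factor is a bump in the additive variables $\xi/A'$, $\eta/B'$ and $\tau B'(\xi_1 - c)/Z$. So each piece has norm $O(1)$. Every row meets one piece and every column meets $O(T)$ of them. Lemma \ref{glue} completes the proof. \fin

\subsection{The $L_4$-estimate}

As in \cite{LL}, we build cutoffs one matrix entry at a time.

\begin{proposition} \label{four}
We have $\|m_\Psi\|_{M_4} \lesssim R^{20}$.
\end{proposition}

\dem Let $\psi(X) = \prod_{i,j} F_{ij}(X_{ij})$ for nine bumps $F_{ij}$ on $\R$. We shall prove
\begin{equation} \label{prod}
\|\psi(\cdot/\Lambda)\|_{M_4} \lesssim (1 + \log \Lambda)^{10} \quad \mbox{for} \quad \Lambda \ge 1.
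\end{equation}
This suffices. Indeed, by multilinearity the constant in \eqref{prod} is $O(\prod \|F_{ij}\|_{\mathcal{C}^{N_0}})$ for some $N_0$. Fourier inversion writes $\Psi$ as an integral of products $\psi_1(X)\psi_2(Y)$ whose factors have the form $\chi(t)e^{i\tau t}$. Finally, the inverse transpose is an automorphism of $\G$, so it preserves multiplier norms.

Let $\epsilon = \Lambda^{-2}/20$. Let $\xi,\xi'$ be independent random points of the unit disc of $\R^2$, with a fixed smooth density. Given a bump $F$ on $\R$, define
$$\widetilde{F}(X) = \E \, F \big( \big\langle (1,\epsilon\xi), X(1,\epsilon\xi') \big\rangle \big).$$
Put $D = \epsilon^{-2/3}\diag(1,\epsilon,\epsilon) \in \G$ and $\Lambda' = \epsilon^{-4/3}\Lambda$. Then $\widetilde{F}(g/\Lambda) = m(DgD)$ for $m(g) = \E \, F(\langle (1,\xi), g(1,\xi') \rangle/\Lambda')$. Take $s = 1/(8\log\Lambda')$ and $z = s + i\tau$. Mellin inversion for the even and odd parts of $F$ gives, for $t \neq 0$,
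$$F(t) = \sum_{\varepsilon=0,1} \int_\R b_\varepsilon(z) [t]_\varepsilon^{-z} d\tau \quad \mbox{with} \quad |b_\varepsilon(z)| \lesssim |z|^{-1}(1+|z|)^{-4}.$$
The function $\E [\langle (1,\xi), g(1,\xi') \rangle]^{-z}_\varepsilon$ has the form considered in Proposition \ref{coef}, with $\|h\|_{\mathcal{C}^1} \lesssim 1+|z|$ and $\|h'\|_\infty \lesssim 1$. Since $|\Lambda'^z| \lesssim 1$, we deduce
$$\|\widetilde{F}(\cdot/\Lambda)\|_{M_4} \lesssim s^{-1} \int_\R \frac{d\tau}{|z|(1+|z|)^2} \lesssim s^{-1} \log(s^{-1}) \lesssim (1+\log\Lambda)^{\frac{10}{9}}.$$
Translating by cyclic permutation matrices, we smooth each $F_{ij}(X_{ij})$ in the same way. The product $\widetilde{\psi}$ of the nine smoothed factors then satisfies \eqref{prod}.

The smoothing changes each entry by at most $9\epsilon \max_{i,j} |X_{ij}|$. Looking at the largest entry, we see that $\widetilde{\psi}$ is supported in a ball of radius $O(1)$. It follows that $(\psi - \widetilde{\psi})/\epsilon$ is a bump, with one derivative less. As $|g^{-1}| \lesssim |g|^2$ on $\G$, Proposition \ref{inf3} applies to it with $(\Lambda_1,\Lambda_2) = (\Lambda,\Lambda^2)$. Thus $(\psi - \widetilde{\psi})(\cdot/\Lambda)$ has norm $\lesssim \epsilon \Lambda^{3/2}(1+\log\Lambda)^3 \lesssim 1$ in $M_\infty$, and so in $M_4$. This proves \eqref{prod}. \fin

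\subsection{From Lie derivatives to bumps}

\noindent \textbf{Proof of Theorem A.} By duality we assume $p \ge 2$. Pick a smooth $\chi$ supported in $[\frac12,2]$ with $\sum_{j \ge 0} \chi(2^{-j}t) = 1$ for $t \ge 1$. Decompose $m$ into the pieces
$$\chi(|g|/\Lambda_1) \, \chi(|g^{-1}|/\Lambda_2) \, m(g) \quad \mbox{with} \quad \Lambda_1, \Lambda_2 \in \{1,2,4,\ldots\}.$$
On the support of a nonzero piece, the singular values of $g$ are comparable to the entries of $a = \diag(\Lambda_1, \Lambda_2/\Lambda_1, 1/\Lambda_2)$. Hence $\w(g) \approx \mathrm{W}$ and $1 + \log \w(g) \approx R$. We claim that the piece equals $\mathrm{W}^{-\delta_p}R^{-23} m_\Psi$ for some bump $\Psi$.

Write $(X,Y) = (g/\Lambda_1, g^{-1}/\Lambda_2)$. Apply Gaussian elimination to $g$, choosing a largest entry as the pivot at each step. After multiplying $g$ on both sides by signed permutation matrices in $\mathrm{SO}(3)$, we get $g = n^- d \, n^+$ with bounded lower and upper unipotent factors and $|d_1| \gtrsim |d_2| \gtrsim |d_3|$. In particular $|X_{11}| \gtrsim 1$ and $|Y_{33}| \gtrsim 1$. Using a fixed finite partition of unity in $(X,Y)$, we may therefore restrict to the region where these two bounds hold. There we have, for $j=2,3$,
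$$n^-_{j1} = \frac{X_{j1}}{X_{11}}, \quad n^+_{1j} = \frac{X_{1j}}{X_{11}}, \quad n^-_{32} = -\frac{Y_{32}}{Y_{33}}, \quad n^+_{23} = -\frac{Y_{23}}{Y_{33}},$$
and $d = \diag(X_{11}, Y_{33}/X_{11}, 1/Y_{33}) \, a$. These formulas make sense for every pair $(X,Y)$ in the region. They give $g = h_1(X,Y) \, a \, h_2(X,Y)$, for fixed smooth maps $h_1,h_2$ into a compact subset of $\G$. The Euclidean derivatives of $m(h_1 a h_2)$ are controlled by the derivatives $d_L^\alpha d_R^\beta m$ at $h_1ah_2$, where $\w \approx \mathrm{W}$. This proves the claim.

Interpolating between Propositions \ref{inf3} and \ref{four} and the trivial $L_2$-bound gives $\|m_\Psi\|_{M_p} \lesssim R^{20} \, \mathrm{W}^{\delta_p}$. Thus each piece has norm $O(R^{-3})$, and this is summable over the dyadic pairs $(\Lambda_1,\Lambda_2)$. \fin

\section{\bf Proof of Theorem B}

\subsection{Euclidean symbols}

\begin{proposition} \label{infn}
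Let $\psi$ be a bump on $M_n(\R)$ and $\Lambda \ge 1$. Then, on $\SL$,
$$\|\psi(\cdot/\Lambda)\|_{M_\infty} \lesssim \Lambda^{\sigma_n} (1+\log\Lambda).$$
\end{proposition}

\dem Let $k = [n/2]$ and $l = n-k$. In blocks of sizes $k$ and $l$, write
$$x = \begin{pmatrix} 1 & \xi \\ 0 & 1 \end{pmatrix} \begin{pmatrix} a & 0 \\ 0 & b \end{pmatrix} \kappa \quad \mbox{with} \quad \kappa \in \mathrm{SO}(n), \quad \det a \det b = 1.$$
Use primes for the coordinates of $y$. Pick $\chi \in \mathcal{C}_c^\infty(\mathrm{GL}_k(\R) \times \mathrm{GL}_l(\R))$ with Haar integral $1$. For $z = (\alpha,\beta)$ in this group, set $u = \alpha^{-1}a$, $v = \beta^{-1}b'$ and
$$M_z(x,y) = \chi(u,v) \, \psi(x^{-1}y/\Lambda).$$
Then $\psi(x^{-1}y/\Lambda) = \int M_z(x,y) \, dz$. Moreover
$$\frac{x^{-1}y}{\Lambda} = \kappa^{-1} \begin{pmatrix} u^{-1}P & u^{-1}Sv \\ 0 & Qv \end{pmatrix} \kappa',$$
where $P = \alpha^{-1}a'/\Lambda$, $Q = b^{-1}\beta/\Lambda$ and $S = \alpha^{-1}(\xi'-\xi)\beta/\Lambda$. So $M_z$ is a fixed bump in the additive variables $(\kappa,\kappa',u,v,P,Q,S)$, and $\|M_z\|_S \lesssim 1$.

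Restrict the integral to $|\det\alpha \det\beta| \approx D$, with $D$ dyadic. If the row $x$ meets $M_z$, then $u$ lies in a compact set, $|Q| \lesssim 1$ and $|\det Q| \approx D\Lambda^{-l}$. If the column $y$ meets $M_z$, then $v$ lies in a compact set, $|P| \lesssim 1$ and $|\det P| \approx D^{-1}\Lambda^{-k}$. In a bounded subset of $M_l(\R)$, the set $\{|\det| \le t\}$ has Lebesgue measure $O(t)$, by Gram-Schmidt. Hence $\{|\det| \approx t\}$ has Haar measure $O(t^{1-l})$ there. Lemma \ref{glue} bounds this part of the integral by
$$\big( (\Lambda^l/D)^{l-1} (\Lambda^kD)^{k-1} \big)^{\frac12} = \Lambda^{\frac{n(l-1)}{2}} (\Lambda^kD)^{\frac{k-l}{2}}.$$
Only the values $\Lambda^{-k} \lesssim D \lesssim \Lambda^l$ contribute. Since $k \le l$ and $n(l-1)/2 = \sigma_n$, summation in $D$ gives the assertion. \fin

\noindent \textbf{Proof of Theorem B ii).} A dyadic partition gives $m(X) = \sum_{j \ge 0} 2^{-js}\psi_j(2^{-j}X)$ for bumps $\psi_j$. By Proposition \ref{infn} and interpolation with $L_2$, the $j$-th term has norm $\lesssim (1+j) 2^{j(\sigma_n|1-2/p| - s)}$ in $M_p$. \fin

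\subsection{An estimate on Grassmannians}

Fix $1 \le k < n/2$ and $2 < p \le \infty$, and put
$$r = n-2k \qquad \mbox{and} \qquad \alpha = \frac{kr}{2} - \frac{k(n-k)}{p}.$$
We identify $M_k(\R)$ with $\R^{k^2}$ through the norm $\|X\|_2^2 = \tr(X^*X)$. The word radial refers to this norm.

\begin{proposition} \label{grass}
Let $\Phi$ be continuous on $[0,k]$. Assume that $\Phi(\tr PQ)$ is a Schur multiplier of norm at most $1$ on $S_p$, where $P$ and $Q$ range over the rank $k$ orthogonal projections of $\R^n$. Let $v \in \mathcal{C}_c^\infty(M_k(\R))$ be radial, with $\int v(X) \|X\|_2^{2j} dX = 0$ for $0 \le j < kr$. Then, for all $\delta > 0$ small enough in terms of $v$,
$$\Big| \int \Phi \big( \delta^2\|X\|_2^2 \big) v(X) \, dX \Big| \le C_{v,n,p} \, \delta^\alpha.$$
\end{proposition}

\dem The radial function $\widehat{v}$ vanishes to order $2kr$ at the origin. By the Paley-Wiener theorem, $v = \Delta^{kr}b$ for some radial $b \in \mathcal{C}_c^\infty$. The average of the differential operator $\det(\partial)^{2r}$ over $\mathrm{O}(k^2)$ is a positive multiple of $\Delta^{kr}$. As we integrate against a radial function, we may replace $v$ by $v_1 = \det(\partial)^{2r}b$.

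\noindent \textbf{A. The test kernel.} Let $x = (A,Z) \in M_{k \times r} \times M_k$ and $y = (B,Z') \in M_{r \times k} \times M_k$ be close to $0$, and set
$$U = \begin{pmatrix} 1 & A & Z \end{pmatrix}, \qquad V = \begin{pmatrix} Z' \\ B \\ 1 \end{pmatrix}, \qquad UV = Z + Z' + AB.$$
Let $P$ be the projection on the row space of $U$, and $Q$ the projection on the column space of $V$. These are two charts of the Grassmannian. We have $\tr PQ = \|X\|_2^2$, where
$$X = \Gamma_1 \, UV \, \Gamma_2, \qquad \Gamma_1 = (UU^*)^{-\frac12}, \qquad \Gamma_2 = (V^*V)^{-\frac12}.$$
The derivative of $Z' \mapsto X$ at the origin is the identity. Let $J$ be its Jacobian. Choose a cutoff $\chi_1(Z')$ equal to $1$ near $0$ and a smooth probability density $\chi_2(x,B)$. We take the support of $\chi_1$ small, and then that of $\chi_2$ much smaller. Define
$$K_\delta(x,y) = \delta^{-k^2} v_1(X/\delta) \, \chi_1(Z') \, \chi_2(x,B) \, J(x,y).$$
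For small $\delta$, changing variables from $Z'$ to $X$ gives
$$\iint \Phi(\tr PQ) K_\delta(x,y) \, dx \, dy = \int \Phi \big( \delta^2\|X\|_2^2 \big) v_1(X) \, dX.$$
The left side is a coefficient of the operator with kernel $\Phi(\tr PQ) K_\delta$ between two fixed indicator functions. So it is $O(\|K_\delta\|_{S_p})$.

\noindent \textbf{B. Its Schatten norm.} By multiplicativity of the determinant,
$$v_1(\Gamma_1Y\Gamma_2) = (\det\Gamma_1\det\Gamma_2)^{-2r} \det(\partial_Y)^{2r} \big[ b(\Gamma_1Y\Gamma_2) \big].$$
Thus $K_\delta(x,y) = \delta^{-k^2} (\det(\partial_Y)^{2r}a)(x,y,UV/\delta)$, where $a(x,y,Y)$ is smooth, compactly supported and independent of $\delta$. By Fourier inversion in $(x,y)$, it suffices to consider the restriction to bounded sets of kernels
$$\delta^{-k^2} v_2 \big( (Z+Z'+AB)/\delta \big) \quad \mbox{with} \quad v_2 = \det(\partial)^{2r}a_0,$$
where $a_0$ is a bump. Their Hilbert-Schmidt norm is $O(\delta^{-k^2/2})$. For the operator norm we drop the restriction and take Fourier transforms in $Z$ and $Z'$. At frequency $T \in M_k(\R)$ we find the kernel $\widehat{v_2}(\delta T) e^{i \langle T, AB \rangle}$. The map $A \mapsto A^*T$ has Jacobian $|\det T|^r$. By Plancherel's theorem, the operator norm is at most a constant times
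$$\sup_T |\widehat{v_2}(\delta T)| \, |\det T|^{-\frac r2} = \delta^{\frac{kr}{2}} \sup_T |\widehat{a_0}(T)| \, |\det T|^{\frac{3r}{2}} \lesssim \delta^{\frac{kr}{2}}.$$
H\"older's inequality gives $\|K_\delta\|_{S_p} \lesssim \delta^{\frac{kr}{2}(1-\frac2p) - \frac{k^2}{p}} = \delta^\alpha$. \fin

\subsection{Rigidity for radial multipliers}

\noindent \textbf{Proof of Theorem B i).} Normalize $\|S_m\| = 1$, so that $|\varphi| \le 1$. Choose $k$ attaining the maximum in $c = c_n(p)$. Then $c = \alpha n/r$, and this is positive by our assumption on $p$. Put $\phi(t) = \varphi(\sqrt t)$ and $N = kr$. Given $\lambda \ge 2$, restrict $S_m$ to the rows and columns
$$x^{-1} = \lambda^{-\frac kn} \big( 1 + (\lambda-1)P \big) \qquad \mbox{and} \qquad y = \lambda^{-\frac kn} \big( 1 + (\lambda-1)Q \big).$$
Restriction of a continuous symbol does not increase its norm \cite[Theorem 1.19]{LdlS}. We compute
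$$|x^{-1}y|^2 = \frac{\lambda^{-4k/n}}{n} \Big( n + 2k(\lambda^2-1) + (\lambda^2-1)^2 \tr PQ \Big) =: t \big( 1 + \delta_t^{-2} \tr PQ \big).$$
Here $t \approx \lambda^{2r/n}$ takes all large values, and $\delta_t \approx \lambda^{-1} \approx t^{-n/2r}$. Proposition \ref{grass} with $\delta = \epsilon\delta_t$ gives, for $t$ large, $0 < \epsilon \le 1$ and every $v$ as in that statement,
\begin{equation} \label{test}
\Big| \int \phi \big( t(1+\epsilon^2\|X\|_2^2) \big) v(X) \, dX \Big| \le C_v \, \epsilon^\alpha t^{-\frac c2}.
\end{equation}

Pick a radial $b \in \mathcal{C}_c^\infty(M_k(\R) \setminus \{0\})$ with $\int b = 1$ and $\int b(X)\|X\|_2^{2j} dX = 0$ for $1 \le j < N$. Let
$$\phi_\epsilon(t) = \int \phi \big( t(1+\epsilon^2\|X\|_2^2) \big) b(X) \, dX.$$
Taking $v(X) = b(X) - 2^{k^2}b(2X)$ in \eqref{test} gives $|\phi_\epsilon(t) - \phi_{\epsilon/2}(t)| \lesssim \epsilon^\alpha t^{-c/2}$. Since $\phi_\epsilon \to \phi$ as $\epsilon \to 0$, summation yields
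\begin{equation} \label{smooth}
|\phi(t) - \phi_1(t)| \lesssim t^{-\frac c2}.
\end{equation}
In polar coordinates, $\phi_1(t) = \int \phi(t\tau)\mu(\tau) \, d\tau$ for some $\mu \in \mathcal{C}_c^\infty(1,\infty)$. Hence $\phi_1$ is smooth and
$$t^N\phi_1^{(N)}(t) = (-1)^N \int \phi(t\tau) \, (\tau^N\mu)^{(N)}(\tau) \, d\tau.$$
The function $(\tau^N\mu)^{(N)}$ annihilates polynomials of degree less than $N$. So this integral has the form \eqref{test} with $\epsilon = 1$, and $|\phi_1^{(N)}(t)| \lesssim t^{-N-c/2}$. Integrating $N$ times from infinity, $\phi_1$ is a polynomial plus $O(t^{-c/2})$. The polynomial is a constant $\varphi_\infty$, because $\phi_1$ is bounded. Together with \eqref{smooth}, this proves the estimate for large $x = \sqrt t$. It is trivial for bounded $x$.

The last assertion of Theorem B follows from ii) when $s \ge \sigma_n$, and from i) with $p$ large when $0 < s < \sigma_n$. \fin

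\section{\bf Proof of Theorem C}

Let $\G = \mathrm{NAK}$ be an Iwasawa decomposition. Define $H(x) \in \mathfrak{a}$ by $x \in \mathrm{N} e^{H(x)} \K$, and let $\rho$ be the half sum of the positive roots. Given $h$ in the closed positive chamber, let $\Sigma_h$ be the set of elements whose Cartan projection lies at distance $O(1)$ from $h$. We allow this distance to grow from line to line. We use the following classical facts \cite{Kn}. One has $\Xi(g) = \int_\K e^{\rho(H(\kappa g))} d\kappa$ and $|\Sigma_h| \lesssim e^{2\rho(h)}$. Moreover, for $g \in \Sigma_h$,
$$|H(g)| \lesssim 1+|h| \qquad \mbox{and} \qquad e^{-\rho(h)} \lesssim \Xi(g) \lesssim (1+|h|)^C e^{-\rho(h)}.$$
As $\Sigma_h$ is $\K$-invariant, Chebyshev's inequality gives for every $i \in \mathfrak{a}$
\begin{equation} \label{vol}
\big| \{ g \in \Sigma_h : H(g) = i + O(1) \} \big| \lesssim e^{-\rho(i)} \int_{\Sigma_h} \Xi \lesssim (1+|h|)^C e^{\rho(h) - \rho(i)}.
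\end{equation}

\begin{lemma} \label{shell}
Let $m$ be supported in $\Sigma_h$, with left and right Lie derivatives bounded by $1$ up to order $N = [\dim\G/2]+1$. Then $\|m\|_{M_\infty} \lesssim (1+|h|)^C e^{\rho(h)/2}$.
\end{lemma}

\dem Tile $\mathfrak{a}$ by unit cubes $Q_j$, with centers $j$ in a lattice. Split $m(x^{-1}y)$ into the blocks $H(x) \in Q_j$, $H(y) \in Q_{j+i}$. Only $O((1+|h|)^C)$ values of $i$ contribute, and for fixed $i$ the kernel is block diagonal in $j$. So we consider a single block. Exchanging rows and columns, we may assume $\rho(i) \ge 0$. This exchanges left and right derivatives, which is why both are needed.

Let $\chi$ be a smooth function with integral $1$, supported in a small coordinate ball $\Omega$ around the identity. Then $m(x^{-1}y) = \int_\G M_z(x,y) \, dz$ for $M_z(x,y) = \chi(z^{-1}y) m(x^{-1}y)$. The number $M_z(x,y)$ is the value at $z^{-1}y$ of the function $u \mapsto \chi(u) m(x^{-1}zu)$. These functions are uniformly bounded in the $L_2$-Sobolev space of order $N$ on $\Omega$, where point evaluations are bounded. This factorizes $M_z$ with norm $O(1)$.

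The column $y$ meets $M_z$ only if $z \in y\Omega^{-1}$. The row $x = ne^{H(x)}\kappa$ meets $M_z$ within our block only if $g = (ne^{H(x)})^{-1}z$ belongs to the set in \eqref{vol}. We conclude by Lemma \ref{glue}. \fin

\noindent \textbf{Proof of Theorem C.} Partition $\G$ according to the unit cube which contains the Cartan projection. Convolve the indicator functions on both sides with $\chi$. This gives a partition of unity $(\eta_h)$, with $\eta_h$ supported in $\Sigma_h$ and uniformly bounded left and right derivatives. Lemma \ref{shell} and interpolation with $L_2$ give
$$\|\eta_h m\|_{M_p} \lesssim (1+|h|)^C e^{(|\frac12 - \frac1p| - \theta)\rho(h)}.$$
This is summable, since $\rho(h) \gtrsim |h|$ in the positive chamber.

In $\SL$ we have $\rho(h) = \sum_j (n-j)h_j \le \frac{n(n-1)}{2}h_1$, so $\Xi(g) \gtrsim |g|^{-n(n-1)/2}$. Hence a multiple of $|g|^{-\theta n(n-1)/2}$ satisfies the hypothesis. If $n$ is odd and $0 < \theta < \frac12$, then $\theta n(n-1)/2 < \sigma_n$. By Theorem B, this symbol is not an $L_p$-multiplier for large $p$. \fin

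\section{\bf Final comments}

\noindent \textbf{A. Local singularities.} Our symbols are smooth at the identity. For $1<p<\infty$ one may add to them any compactly supported symbol covered by the local Mikhlin theorems of \cite{CGPT,PRS}. The resulting criteria have the local behavior found there and the asymptotic behavior found here.

\noindent \textbf{B. Lattices.} The sufficient conditions in Theorems A, B and C also give multipliers on every discrete subgroup, such as $\mathrm{SL}_n(\Z)$. No restriction theorem is needed. The $L_\infty$-bounds are factorizations, so they restrict. The kernel inequalities of Section \ref{S2} hold for arbitrary finite families of rows and columns in $\G$. Therefore the proofs of Lemma \ref{boot} and Proposition \ref{coef} work with sums over the subgroup in place of integrals, and after any fixed right translations of the rows and of the columns. This covers the translates of the symbols used in Proposition \ref{four}.

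\noindent \textbf{C. What remains open.} For $n \ge 4$ and a fixed $2<p<\infty$ we do not determine the critical exponent of radial decay. Theorem B places it between $\max\{0,c_n(p)\}$ and $\sigma_n(1-\frac2p)$. These bounds agree at $p=\infty$, and they have the same order in $n$ for each $p$. When $n=3$, Theorem A and the inequality $\w(g) \lesssim |g|^3$ show that the lower bound is the true value. Deciding whether any decay is needed for $n \ge 4$ and $p$ close to $2$ is tied to Kakeya-type problems \cite{dlS}, and we make no claim on approximation properties there. We have not optimized the logarithmic power in Theorem A, nor the number of derivatives in Theorems A and B.

\end{document}
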